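\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qab}{\mathbb{Q}^{\rm ab}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\Xo}{X^{\rm o}}
\newcommand{\diff}{\mathfrak{d}}
\newcommand{\h}{\operatorname{h}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\bfa}{{\boldsymbol{a}}}
\newcommand{\bfb}{{\boldsymbol{b}}}
\newcommand{\bfu}{{\boldsymbol{u}}}
\newcommand{\bfy}{{\boldsymbol{y}}}
\newcommand{\bfz}{{\boldsymbol{z}}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
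\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Galois groups of sparse polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the non-cyclotomic part of $1\pm x^{a_1}\pm\dots\pm x^{a_k}$, $k\ge2$, has alternating or symmetric Galois group over $\Q$, for all vectors of coprime exponents outside a finite union of hyperplanes.

More generally, we consider the restrictions of a fixed polynomial to the one-parameter subgroups of an algebraic torus. Under a condition on their reductions modulo primes, we determine the Galois groups of their non-cyclotomic irreducible factors up to index $2$, or $4$ in the reciprocal case. The main step is a bound for the ramification of the roots, obtained from an interpolation determinant and from results on unlikely intersections.
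\end{abstract}

\maketitle

\section{Introduction}

A polynomial with integer coefficients
\begin{equation}\label{eq:f}
f=c_0+c_1x^{a_1}+\dots+c_kx^{a_k},\qquad 0<a_1<\dots<a_k=n,
\end{equation}
is regarded as sparse when $k$ and the $c_i$'s are fixed and the degree $n$ is large. Its \emph{non-cyclotomic part} is what remains of it after removing all cyclotomic factors. We study the Galois group of this part over $\Q$.

Whether this group is transitive depends on the linear relations between the exponents. For $k\ge2$ and $\bfa=(a_1,\dots,a_k)\in\Z^k$, set
\[
\lambda(\bfa)=\min\{|\bfb| \mid \bfb\in\Z^k\setminus\{0\},\ a_1b_1+\dots+a_kb_k=0\},
\]
where $|\cdot|$ is the maximum norm. By work of Ljunggren \cite{Lju60} and Schinzel \cite{Sch69,Sch00}, the non-cyclotomic part of $f$ is irreducible when $\lambda(\bfa)$ is large in terms of the coefficients. A restriction of this kind is needed, since $f$ might be a product of two trinomials. When moreover the exponents are coprime, one expects the Galois group to be the symmetric group, or at least to contain the alternating group.

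\bigskip

For trinomials, this is known in many cases. The polynomial $x^n-x-1$ is irreducible by a theorem of Selmer \cite{Sel56}, and its group is $S_n$ by Nart and Vila \cite{NV79} and Osada \cite{Osa87}. Recently, Garmi has computed the group of $x^n+ax^m+b$ for $1\le|ab|\le3$, $n$ large and $m$ prime to $n$ \cite{Gar26}. These results depend on a special property of trinomials: at a prime not dividing the coefficients, the inertia group is trivial or generated by a transposition. With four terms, the number of multiple roots modulo a prime is already unbounded. For instance, if an even integer $m$ divides $a_1$ and $a_3-a_2$, then
\begin{equation}\label{eq:quad}
1+x^{a_1}+x^{a_2}-x^{a_3}
\end{equation}
is divisible modulo $2$ by $(1+x^{m/2})^2$.

For an arbitrary number of terms, the strongest result that we know of is due to Amoroso and David \cite{AD22}. Using lower bounds for the height in tori, they showed that the order of the Galois group of an irreducible sparse polynomial grows faster than any power of the degree. For dense random polynomials, the group is known to contain the alternating group with high probability in several models \cite{BV19,BKK23}, but these results do not apply when the number of terms is fixed.

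Our first result determines the group up to index $2$, for any number of terms.

\begin{theorem}\label{thm:few}
Let $k\ge2$ and let $c_0,\dots,c_k$ be nonzero integers with $c_0,c_k\in\{\pm1\}$. There is a constant $B$, depending only on these integers, such that if the exponents in \eqref{eq:f} satisfy
\[
\lambda(\bfa)>B\quad\text{and}\quad\gcd(c_1a_1,\dots,c_ka_k)=1,
\]
then the non-cyclotomic part of $f$ is irreducible of degree $d\ge n/B$, and its Galois group over $\Q$ is $A_d$ or $S_d$.
\end{theorem}

When all the coefficients are $\pm1$, the second condition says only that the exponents are coprime. We obtain the following statement, which includes the case of polynomials with coefficients $0$ and $1$.

\begin{corollary}\label{cor:signs}
For each $k\ge2$ there is a finite union of hyperplanes of $\Q^k$ such that, for all coprime exponents $0<a_1<\dots<a_k$ outside it and all choices of signs, the non-cyclotomic part of
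\[
1\pm x^{a_1}\pm\dots\pm x^{a_k}
\]
is irreducible and has alternating or symmetric Galois group. In particular, only $O_k(T^{k-1})$ vectors of coprime exponents with $a_k\le T$ are exceptional.
\end{corollary}

Schinzel's method proves irreducibility over totally real fields and CM fields \cite[Chapter 6]{Sch00}. Theorem \ref{thm:few} gives it over number fields of any type, with a constant that does not depend on the field.

\begin{corollary}\label{cor:fields}
In the setting of Theorem \ref{thm:few}, the non-cyclotomic part of $f$ is irreducible over every number field of degree less than $d$, and any $d-1$ of its roots are multiplicatively independent.
\end{corollary}

Theorem \ref{thm:few} is deduced from Theorem \ref{thm:main}, which concerns the polynomials $F(1,x^{a_1},\dots,x^{a_k})$ for a fixed form $F$ of any degree. That result treats each irreducible factor separately, and so it also applies to reciprocal polynomials, whose irreducibility is not known in general. Here is another particular case of it. We denote by $C_2\wr S_m$ the group of permutations of $2m$ points that preserve a given partition into pairs.

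\begin{theorem}\label{thm:gap}
Let $P,Q\in\Z[x]$ be coprime in $\Q[x]$ and not both constant, with $P(0)Q(0)\ne0$. Let $e$ be a sufficiently large integer. Suppose that, for every prime $p$, the reductions $\bar P$ and $\bar Q$ are nonzero and $x^e\bar P/\bar Q$ is not a $p$-th power in $\F_p(x)$.

Let $g$ be a non-cyclotomic irreducible factor of $x^eP+Q$, of degree $d$ and with Galois group $G$. Then either $G$ contains $A_d$, or the set of roots of $g$ is stable under one of the maps $x\mapsto\pm1/x$ and $G$ has index at most $4$ in $C_2\wr S_{d/2}$.
\end{theorem}

\bigskip

We outline the proof of Theorem \ref{thm:few}. As in \cite{FGS08,ALS15,ASZ17}, we view the roots of $f$ as the intersection of a fixed hypersurface $X\subset\Gm^k$ with a varying one-parameter subgroup. Any further equation of bounded degree makes this intersection unlikely, and so it has few solutions among the non-torsion roots. These roots have height $O(1/n)$ and, as in \cite{AD22}, lower bounds for the height show that they generate large fields. We use this only for single roots and for pairs of roots.

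What remains is to exclude that $\Q(\alpha)$, for a root $\alpha$, contains a field $K\ne\Q$ of small degree. For this, we form a determinant of bounded size by evaluating monomials on $X$ at conjugates of $\alpha$ over $K$. By the results on unlikely intersections, it can be chosen nonzero. The different of $K$ divides the value of $f'$ at each of these conjugates, and we deduce that a high power of this different divides the determinant. This contradicts Minkowski's bound for the discriminant of $K$. Hence the Galois group is primitive.

The same determinant shows that each inertia group moves less than one third of the roots. We conclude with a theorem of Liebeck and Saxl, which is the only place where the classification of finite simple groups is used.

\bigskip

Two questions are left open. The first one is whether the discriminant can be a square.

\begin{problem}
Show that the alternating group does not occur in Theorem \ref{thm:few}.
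\end{problem}

The second one concerns the hypotheses on the coefficients. They exclude polynomials like $x^n+cx^m+c$ with $|c|>1$, for which a prime dividing $c$ can be totally ramified.

\begin{problem}
Extend Theorem \ref{thm:few} to arbitrary nonzero coefficients, assuming only that the exponents are coprime and that $\lambda(\bfa)$ is large.
\end{problem}

\section{Notation and auxiliary results}

\subsection{Restrictions to one-parameter subgroups}\label{sec:setting}

We fix $k\ge2$ and a form $F\in\Z[y_0,\dots,y_k]$ of degree $\delta$. We assume that $F$ is irreducible over $\Qb$ and that its Newton polytope has dimension $k$. Setting $y_0=1$, it defines an irreducible hypersurface $X$ of $\Gm^k=(\Qb^\times)^k$ with finite stabilizer. A \emph{coset} is a translate of a subtorus of $\Gm^k$.

For $\bfa\in\Z^k\setminus\{0\}$ and a form $R$, we write $x^\bfa=(x^{a_1},\dots,x^{a_k})$ and $R(x^\bfa)=R(1,x^{a_1},\dots,x^{a_k})$. Set
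\[
f=F(x^\bfa)\in\Z[x^{\pm1}],\qquad D=\sum_{i=1}^k a_iy_i\frac{\partial F}{\partial y_i}\in\Z[y_0,\dots,y_k],
\]
so that
\begin{equation}\label{eq:D}
D(x^\bfa)=xf'(x).
\end{equation}
We denote by $Z_\bfa$ the set of roots of $f$ in $\Qb^\times$ that are not roots of unity.

The \emph{weight} of a monomial $\bfy^\bfu$ is $\langle\bfu,\bfa\rangle=u_1a_1+\dots+u_ka_k$. The \emph{width} of a nonzero form is the difference between the largest and the smallest weight of its monomials. The width of a product is the sum of the widths. We denote by $n$ the width of $F$ and set
\[
\nu=n^{1-1/(2k)}\ge n^{3/4}.
\]
By the hypothesis on the Newton polytope, $n/|\bfa|$ lies between two positive constants. If $\lambda(\bfa)>\delta$, the monomials of $F$ have distinct weights, and so $f$ has exactly $n$ nonzero roots, counted with multiplicity.

Unless otherwise stated, constants depend only on $F$. We write $\lambda(\bfa)\gg1$ to mean that $\lambda(\bfa)$ exceeds a suitable constant. Since $\lambda(\bfa)\le|\bfa|$, this also makes $n$ as large as we wish.

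\begin{definition}\label{def:adm}
A prime $p$ is \emph{of the first kind} for $\bfa$ if the lowest and the highest coefficients of $f$ are prime to $p$, and the reductions of $F$ and $D$ are coprime in $\F_p[y_0,\dots,y_k]$. It is \emph{of the second kind} if the reduction of $f$ has at least $n-\sqrt n$ simple roots in $\overline{\F}_p^\times$.

The vector $\bfa$ is \emph{admissible} if $\lambda(\bfa)>\delta$ and every prime is of the first or of the second kind.
\end{definition}

\begin{remark}\label{rem:coprime}
If $\bfa$ is admissible, then the differences of the exponents of $f$ are coprime. Indeed, if all these exponents were congruent to $e$ modulo a prime $p$, then $D\equiv eF \pmod p$, and the reduction of $x^{-e}f$ would be a $p$-th power. Hence $p$ would be of neither kind. In particular, an admissible vector has coprime coordinates.
\end{remark}

\subsection{Heights and ramification}

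We denote by $\h$ the absolute logarithmic Weil height, and by $\Qab$ the maximal abelian extension of $\Q$. We need weak forms of the lower bounds of Amoroso and Zannier \cite{AZ00} and of Amoroso and David \cite{AD99}, in this order.

\begin{theorem}\label{thm:lower}
For every $\varepsilon>0$ there is $c(\varepsilon)>0$ such that, for $\alpha,\beta\in\Qb^\times$:
\begin{enumerate}
\item if $\alpha$ is not a root of unity, then $\h(\alpha)\ge c(\varepsilon)\,[\Qab(\alpha):\Qab]^{-1-\varepsilon}$;
\item if $\alpha$ and $\beta$ are multiplicatively independent, then
\[
\h(\alpha)\h(\beta)\ge c(\varepsilon)\,[\Q(\alpha,\beta):\Q]^{-1-\varepsilon}.
\]
\end{enumerate}
\end{theorem}

Let $L/\Q$ be a finite Galois extension. For a prime $p$, let $V_p$ be the set of valuations $v$ of $L$ above $p$, normalized by $v(p)=1$, and let $I_v\subset\Gal(L/\Q)$ be the inertia group of $v$. For $\xi\in L^\times$, the equality $\h(\xi)=\h(1/\xi)$ gives
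\begin{equation}\label{eq:liouville}
\sum_p\frac{\log p}{\#V_p}\sum_{v\in V_p}\max(0,v(\xi))\le\h(\xi).
\end{equation}

For a subfield $K\subset L$, let $\diff_K$ be its different and $\rd(K)=|\operatorname{disc}(K)|^{1/[K:\Q]}$ its root discriminant. Then
\begin{equation}\label{eq:rd}
\sum_p\frac{\log p}{\#V_p}\sum_{v\in V_p}v(\diff_K)=\log\rd(K).
\end{equation}
Minkowski's bound implies that
\begin{equation}\label{eq:minkowski}
\rd(K)\ge\pi/2\quad\text{if }K\ne\Q.
\end{equation}

We also use the following standard facts, see \cite[Chapter III]{Ser79}. If $K\subset K'$, then $v(\diff_K)\le v(\diff_{K'})$. If $I_v$ fixes $K$ pointwise then $v(\diff_K)=0$, and otherwise $v(\diff_K)\ge1/2$. Finally, if the monic minimal polynomial $g$ of $\beta\in L$ has coefficients in the localization $\Z_{(p)}$, then
\begin{equation}\label{eq:different}
v(g'(\beta))\ge v(\diff_{\Q(\beta)})\quad\text{for all }v\in V_p.
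\end{equation}

\subsection{Permutation groups}

The next lemma is a consequence of the classification by Liebeck and Saxl of the primitive groups of small minimal degree.

\begin{lemma}\label{lem:group}
Let $G\subset S_m$ be a primitive group containing an element, different from the identity, that moves fewer than $m/3$ points. Then either $G\supset A_m$, or some ordered pair of distinct points has an orbit of size at most $2m^{3/2}\log_2m$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2]{LS91}, there are $q\ge5$, $1\le l\le q/2$ and $t\ge1$ such that $m=\binom ql^t$ and $A_q^t\subset G\subset S_q\wr S_t$, acting on the $t$-tuples of $l$-element subsets of $\{1,\dots,q\}$. If $l=t=1$, then $G\supset A_m$.

Otherwise, consider the pairs of tuples that differ in exactly one coordinate, where the two subsets have $l-1$ common elements. They form a $G$-stable set of size $m\,t\,l(q-l)$. If $t\ge2$, then $l(q-l)<\binom ql\le\sqrt m$ and $t\le\log_2m$. If $t=1$ and $l\ge2$, then $m\ge\binom q2\ge q^2/4$ and $m\ge2^l$. In both cases $t\,l(q-l)\le2\sqrt m\log_2m$.
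\end{proof}

\section{Unlikely intersections and non-torsion roots}

In this section, we show that the elements of $Z_\bfa$ have small height and large degree, and that few of them satisfy a given extra equation. We first recall the results on algebraic tori that we need.

Let $\Xo$ be the complement in $X$ of the union of the cosets of positive dimension contained in $X$. The following statements are due to Bombieri and Zannier. The first one is in \cite{BZ95} and the others are in the appendix to \cite{Sch00}. For the third one, see also \cite[Theorem 4.1]{BMZ07}.

\begin{theorem}\label{thm:BZ}
\begin{enumerate}
\item\label{BZ1} The set $X\setminus\Xo$ is Zariski closed. Since $X$ has finite stabilizer, it is different from $X$.
\item\label{BZ2} The points of $\Xo$ lying in an algebraic subgroup of dimension $1$ have bounded height.
\item\label{BZ3} For each subvariety $W\subset\Gm^k$ of codimension at least $2$ there is a constant $c_W$ such that, if $\alpha\in\Qb^\times$ is not a root of unity and $\alpha^\bfa\in W$, then $\lambda(\bfa)\le c_W$.
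\end{enumerate}
\end{theorem}

The constant $c_W$ depends on the coefficients of the equations of $W$. When these coefficients vary, we use instead the weak form of the Zilber conjecture, which is a theorem. See \cite{Zil02} or \cite[Theorem 4.6]{Kir09}.

\begin{theorem}\label{thm:weak}
For each $N\ge1$ there is a constant $c(k,N)$ with the following property. Let $W\subset\Gm^k$ be a subvariety defined by polynomials of degree at most $N$, let $T$ be a coset, and let $Y$ be an irreducible component of $W\cap T$ with
\[
\dim(Y)>\dim(W)+\dim(T)-k.
\]
Then $\bfy^\bfb$ is constant on $Y$ for some $\bfb\in\Z^k$ with $0<|\bfb|\le c(k,N)$.
\end{theorem}

\begin{lemma}\label{lem:degrees}
There is a constant $C_0$ such that, if $\lambda(\bfa)\gg1$, then for $\alpha,\beta\in Z_\bfa$:
\begin{enumerate}
\item\label{deg1} $\alpha^\bfa\in\Xo$ and $n\h(\alpha)\le C_0$;
\item\label{deg2} $[\Qab(\alpha):\Qab]\ge2\nu$;
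\item\label{deg3} if $\alpha$ and $\beta$ are multiplicatively independent, then $[\Q(\alpha,\beta):\Q]\ge n\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:BZ}\eqref{BZ1}, we can apply Theorem \ref{thm:BZ}\eqref{BZ3} to $W=X\setminus\Xo$. Hence $\alpha^\bfa\in\Xo$, and $|\bfa|\h(\alpha)$ is bounded by Theorem \ref{thm:BZ}\eqref{BZ2}. This proves \eqref{deg1}. The other statements follow from \eqref{deg1} and Theorem \ref{thm:lower} with $\varepsilon=1/(5k)$, because $n$ is large.
\end{proof}

The next result serves as a zero estimate. Its proof uses an auxiliary subtorus of dimension $2$, a device taken from the proof of \cite[Theorem 4.1]{BMZ07}, see also \cite{ASZ17}.

\begin{lemma}\label{lem:zero}
Let $N\ge1$, and suppose that $\bfa$ is admissible and that $\lambda(\bfa)$ is large in terms of $F$ and $N$. Let $R\in\Qb[y_0,\dots,y_k]$ be a form of degree at most $N$ that is not divisible by $F$. Then
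\[
\#\{\beta\in Z_\bfa\mid R(\beta^\bfa)=0\}<\nu.
\]
\end{lemma}

\begin{proof}
Let $W$ be the zero set of $R$ in $X$. It is empty or of pure dimension $k-2$.

The integer vectors orthogonal to $\bfa$ form a lattice of rank $k-1$ and covolume $O(n)$. By Minkowski's second theorem, this lattice contains independent vectors $\bfb_1,\dots,\bfb_{k-2}$ with
\[
|\bfb_1|\cdots|\bfb_{k-2}|=O(n^{(k-2)/(k-1)}).
\]
The equations $\bfy^{\bfb_i}=1$ define an algebraic subgroup $H$ of dimension $2$, whose identity component $T$ contains all the points $x^\bfa$. By B\'ezout's theorem, $W\cap H$ has $O(Nn^{1-1/(k-1)})$ isolated points, and this is less than $\nu$ for $n$ large. The map $x\mapsto x^\bfa$ is injective by Remark \ref{rem:coprime}. Hence it suffices to show that, if $\beta\in Z_\bfa$ and $\beta^\bfa\in W$, then $\beta^\bfa$ is isolated in $W\cap H$.

Otherwise, this point lies in a component $Y$ of $W\cap T$ with
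\[
\dim(Y)>0=\dim(W)+\dim(T)-k.
\]
By Theorem \ref{thm:weak}, some character $\bfy^\bfb$ is constant on $Y$, with $\bfb\ne0$ bounded in terms of $F$ and $N$. Since $\lambda(\bfa)$ is large, $\langle\bfb,\bfa\rangle\ne0$, and so this character is not trivial on $T$. Its fibers in $T$ are therefore finite unions of cosets of dimension $1$, and $Y$ is one of these cosets. As $\beta^\bfa\in Y\subset X$, this contradicts Lemma \ref{lem:degrees}\eqref{deg1}.
\end{proof}

\begin{lemma}\label{lem:dependent}
Let $\bfa$ be admissible with $\lambda(\bfa)\gg1$, and let $\beta\ne\gamma$ be conjugate elements of $Z_\bfa$ that are multiplicatively dependent. Then $\gamma=\eta/\beta$, where $\eta\in\{\pm1\}$ depends only on $f$. Moreover, $f(\eta/x)$ is a monomial times $f(x)$.
\end{lemma}

\begin{proof}
Write $\beta^s\gamma^t=1$ with $(s,t)\ne(0,0)$. Since $\h(\beta)=\h(\gamma)>0$, we have $|s|=|t|$. Hence $\gamma=\zeta\beta^\sigma$ with $\zeta$ a root of unity and $\sigma=\pm1$.

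The Laurent polynomial
\[
F(1,\zeta^{a_1}y_1^\sigma,\dots,\zeta^{a_k}y_k^\sigma)
\]
is irreducible in $\Qb[y_1^{\pm1},\dots,y_k^{\pm1}]$ and has coefficients in $\Qab$. It vanishes at $\beta^\bfa$, and so at all the conjugates of this point over $\Qab$. There are at least $2\nu$ of them, by Lemma \ref{lem:degrees}\eqref{deg2}. After clearing denominators and homogenizing, Lemma \ref{lem:zero} with $N=k\delta$ shows that this Laurent polynomial is a unit times $F(1,y_1,\dots,y_k)$. Therefore
\begin{equation}\label{eq:symmetry}
f(\zeta x^\sigma)=c\,x^lf(x)\quad\text{for some }c\in\Qb^\times\text{ and }l\in\Z.
\end{equation}

If \eqref{eq:symmetry} holds with $\sigma=1$, then $l=0$ and $\zeta^e=c$ for every exponent $e$ of $f$, and so $\zeta=1$ by Remark \ref{rem:coprime}. Since $\gamma\ne\beta$, we deduce that $\sigma=-1$. If two roots of unity satisfy an identity \eqref{eq:symmetry} with $\sigma=-1$, then their quotient satisfies one with $\sigma=1$, and so they are equal. Thus $\zeta$ is determined by $f$. In particular it is equal to all its conjugates, and $\zeta=\pm1$.
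\end{proof}

\section{Bounds for the ramification}\label{sec:ram}

Throughout this section, $\bfa$ is admissible and $\lambda(\bfa)\gg1$. We fix $\alpha\in Z_\bfa$ and denote by $\Omega$ the set of its conjugates, by $d=\#\Omega$ its degree and by $L=\Q(\Omega)$ its splitting field. By Lemma \ref{lem:degrees}\eqref{deg2},
\begin{equation}\label{eq:d}
2\nu\le d\le n.
\end{equation}

The primes of the second kind are easy to treat.

\begin{lemma}\label{lem:second}
If $p$ is of the second kind and $v\in V_p$, then $I_v$ moves at most $\sqrt n$ elements of $\Omega$.
\end{lemma}

\begin{proof}
Extend $v$ to $\Qb$. By Hensel's lemma, each simple nonzero root of the reduction of $f$ lifts to exactly one root of $f$. If this lift lies in $\Omega$, it is fixed by $I_v$, because $I_v$ acts trivially on the residue field. At most $\sqrt n$ nonzero roots of $f$ are not such lifts.
\end{proof}

\subsection{An interpolation determinant}

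For an integer $N\ge1$, there are $\binom{N+k}{k}$ monomials of degree $N$ in $y_0,\dots,y_k$, and their weights lie in $[-N|\bfa|,N|\bfa|]$. This range is covered by at most $C_1N$ intervals $[t,t+n)$ with $t\in\Z$, for a constant $C_1$. Hence we can choose $t$ so that the set $M$ of monomials of degree $N$ and weight in $[t,t+n)$ has cardinality $r$ with
\begin{equation}\label{eq:r}
\frac{N^{k-1}}{k!\,C_1}\le r\le(N+1)^k.
\end{equation}
Set
\[
j=\lfloor\sqrt N\rfloor,\qquad\rho=j\delta^2(N+1)^{k-2}.
\]
By \eqref{eq:r}, we can fix $N$, depending only on $F$, so large that
\begin{equation}\label{eq:choice}
\rho\le\frac r6\quad\text{and}\quad\log r+C_0<\frac{j\log2}{12}.
\end{equation}
We then take $\lambda(\bfa)$ large enough for Lemma \ref{lem:zero} to hold with this $N$.

For $\beta_1,\dots,\beta_r\in\Omega$, consider the determinant
\[
\Delta=\det\big(\beta_i^{\langle\bfu,\bfa\rangle-t}\big)_{1\le i\le r,\ \bfy^\bfu\in M}\in L.
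\]

\begin{lemma}\label{lem:nonzero}
Let $\Sigma\subset\Omega$ with $\#\Sigma\ge\nu$. There are $\beta_1,\dots,\beta_r\in\Sigma$ such that
\[
\Delta\ne0\quad\text{and}\quad\h(\Delta)<\frac{jr\log2}{12}.
\]
\end{lemma}

\begin{proof}
A nonzero $\Qb$-linear combination $R$ of the monomials in $M$ has width less than $n$, and so it is not divisible by $F$. By Lemma \ref{lem:zero}, $R(\beta^\bfa)\ne0$ for some $\beta\in\Sigma$. Hence the matrix $(\beta^{\langle\bfu,\bfa\rangle-t})$, with rows indexed by $\Sigma$ and columns by $M$, has rank $r$. We take for $\Delta$ a nonzero maximal minor.

The exponents in this determinant lie in $[0,n)$. Expanding it at each place, we get
\[
\h(\Delta)\le\log(r!)+rn\h(\alpha)\le r(\log r+C_0),
\]
and the bound follows from \eqref{eq:choice}.
\end{proof}

\begin{lemma}\label{lem:divisible}
Let $p$ be of the first kind, $v\in V_p$ and $\mu\ge0$. If $v(\diff_{\Q(\beta_i)})\ge\mu$ for $s$ of the indices $i$, then
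\[
v(\Delta)\ge j\mu\Big(s-\frac r6\Big).
\]
\end{lemma}

\begin{proof}
Let $J=(F,D^j)\subset\Z_{(p)}[y_0,\dots,y_k]$, and let $E$ be the part of degree $N$ of the quotient ring by $J$. The reductions of $F$ and $D^j$ are coprime forms of degrees $\delta$ and $j\delta$, and so they form a regular sequence. Therefore $\dim_{\F_p}(E/pE)$ is the coefficient of $z^N$ in
\[
\frac{(1-z^\delta)(1-z^{j\delta})}{(1-z)^{k+1}}
=\frac{(1+\dots+z^{\delta-1})(1+\dots+z^{j\delta-1})}{(1-z)^{k-1}}.
\]
This coefficient is at most $j\delta^2\binom{N+k-2}{k-2}\le\rho$. By Nakayama's lemma, $E$ is generated by $\rho$ elements. The same holds for each submodule of $E$, since $\Z_{(p)}$ is a principal ideal domain.

We apply this to the image in $E$ of the free $\Z_{(p)}$-module with basis $M$. By the theorem on elementary divisors, this free module has a basis $R_1,\dots,R_r$ with $R_l\in J$ for all $l>\rho$.

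The extreme coefficients of $f$ are prime to $p$, and so each $\beta_i$ is a unit at $v$. The change of basis is invertible over $\Z_{(p)}$. Hence
\begin{equation}\label{eq:newbasis}
v(\Delta)=v\big(\det(R_l(\beta_i^\bfa))_{i,l}\big),
\end{equation}
and all the entries of this matrix have nonnegative valuation.

By Gauss's lemma, the monic minimal polynomial $g$ of $\alpha$ lies in $\Z_{(p)}[x]$ and divides $f$ in $\Z_{(p)}[x^{\pm1}]$. From \eqref{eq:D} and \eqref{eq:different} we get
\[
v(D(\beta_i^\bfa))\ge v(g'(\beta_i))\ge v(\diff_{\Q(\beta_i)}).
\]
Also $F(\beta_i^\bfa)=0$. Thus $v(R_l(\beta_i^\bfa))\ge j\mu$ whenever $l>\rho$ and $i$ is one of the $s$ given indices. Each term in the expansion of the determinant in \eqref{eq:newbasis} contains at least $s-\rho$ such entries. The statement follows because $\rho\le r/6$.
\end{proof}

\begin{remark}
The coefficients of $D$ grow with $\bfa$. They intervene only through the change of basis in \eqref{eq:newbasis}, and not in the upper bound for $\h(\Delta)$. This is what allows us to take $N$ independent of $\bfa$.
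\end{remark}

\subsection{Subfields and inertia groups}

We now compare the two estimates for $\Delta$, for two choices of $\Sigma$.

\begin{proposition}\label{prop:subfield}
If $K$ is a subfield of $\Q(\alpha)$ with $[\Q(\alpha):K]\ge\nu$, then $K=\Q$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of conjugates of $\alpha$ over $K$. Then $\#\Sigma\ge\nu$, and $K\subset\Q(\beta)$ for every $\beta\in\Sigma$. Choose $\beta_1,\dots,\beta_r\in\Sigma$ as in Lemma \ref{lem:nonzero}, and let $v\in V_p$.

If $p$ is of the second kind, then $I_v$ fixes some $\beta\in\Sigma$, by Lemma \ref{lem:second} and the inequality $\nu>\sqrt n$. Hence $I_v$ fixes $K$ and $v(\diff_K)=0$. If $p$ is of the first kind, we apply Lemma \ref{lem:divisible} with $\mu=v(\diff_K)$ and $s=r$. In both cases,
\[
\max(0,v(\Delta))\ge\frac56\,jr\,v(\diff_K).
\]
Summing over all $p$ and $v$ and using \eqref{eq:liouville} and \eqref{eq:rd}, we obtain
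\[
\frac56\,jr\log\rd(K)\le\h(\Delta)<\frac{jr\log2}{12}.
\]
Thus $\rd(K)<2^{1/10}<\pi/2$, and $K=\Q$ by \eqref{eq:minkowski}.
\end{proof}

\begin{proposition}\label{prop:inertia}
Every inertia group $I_v$ moves fewer than $d/3$ elements of $\Omega$.
\end{proposition}

\begin{proof}
For primes of the second kind, this follows from Lemma \ref{lem:second} and \eqref{eq:d}.

Let $p$ be of the first kind. The group $\Gal(L/\Q)$ is transitive on $V_p$ and on $\Omega$. Hence the proportion $\theta$ of the elements of $\Omega$ moved by $I_v$ does not depend on $v\in V_p$, and each element of $\Omega$ is moved by $I_v$ for a proportion $\theta$ of the valuations $v\in V_p$.

Choose $\beta_1,\dots,\beta_r$ as in Lemma \ref{lem:nonzero} with $\Sigma=\Omega$, and let $s_v$ be the number of those that are moved by $I_v$. The mean of $s_v$ over $V_p$ is $\theta r$. Lemma \ref{lem:divisible} applies with $\mu=1/2$ and $s=s_v$. Averaging over $V_p$ and using \eqref{eq:liouville}, we get
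\[
\frac{jr}2\Big(\theta-\frac16\Big)\log p\le\h(\Delta)<\frac{jr\log2}{12}.
\]
Since $p\ge2$, it follows that $\theta<1/3$.
\end{proof}

\section{The Galois groups}

\subsection{The general case}

We keep the notation and the assumptions on $F$ from \S\ref{sec:setting}. The following is our main result.

\begin{theorem}\label{thm:main}
There is a constant $B$, depending only on $F$, with the following property. Let $\bfa\in\Z^k$ be admissible with $\lambda(\bfa)>B$. Let $\alpha\in Z_\bfa$ be of degree $d$, and let $G\subset S_d$ be the Galois group of its minimal polynomial.
\begin{enumerate}
\item\label{case1} If neither $1/\alpha$ nor $-1/\alpha$ is conjugate to $\alpha$, then $G\supset A_d$.
\item\label{case2} Otherwise, $d$ is even and $G$ is a subgroup of index at most $4$ of $C_2\wr S_{d/2}$. It contains $U_0\rtimes A_{d/2}$, where $U_0\subset C_2^{d/2}$ is the subgroup of vectors of even weight.
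\end{enumerate}
\end{theorem}

\begin{proof}
We use the notation of \S\ref{sec:ram}. In case \eqref{case1}, set $\phi(x)=x$ and $m=d$. In case \eqref{case2}, let $\eta=\pm1$ be such that $\eta/\alpha\in\Omega$. Then $\beta\mapsto\eta/\beta$ is an involution of $\Omega$ without fixed points that commutes with $G$, and so $G\subset C_2\wr S_{d/2}$. We then set $\phi(x)=x+\eta/x$ and $m=d/2$.

In both cases, $\phi(\Omega)$ is the set of the $m$ conjugates of $\phi(\alpha)$. Let $\bar G\subset S_m$ be the group induced by $G$ on this set. By Lemmas \ref{lem:dependent} and \ref{lem:degrees}\eqref{deg3},
\begin{equation}\label{eq:pairs}
[\Q(\beta,\gamma):\Q]\ge n\nu\quad\text{for all }\beta,\gamma\in\Omega\text{ with }\phi(\beta)\ne\phi(\gamma).
\end{equation}

We first show that $\bar G$ is primitive. Let $K$ be a proper subfield of $\Q(\phi(\alpha))$. There is a conjugate $\beta$ of $\alpha$ over $K$ with $\phi(\beta)\ne\phi(\alpha)$. The degree of $\beta$ over $\Q(\alpha)$ is at most its degree over $K$, which is $[\Q(\alpha):K]$. By \eqref{eq:pairs},
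\[
n\nu\le[\Q(\alpha,\beta):\Q]\le n\,[\Q(\alpha):K].
\]
Proposition \ref{prop:subfield} then gives $K=\Q$, as required.

Next, by \eqref{eq:minkowski} some prime ramifies in $\Q(\phi(\alpha))$. Hence some element of an inertia group acts nontrivially on $\phi(\Omega)$. It moves fewer than $m/3$ points of this set, by Proposition \ref{prop:inertia} and because the fibers of $\phi\colon\Omega\to\phi(\Omega)$ all have the same size. If $\bar G$ does not contain $A_m$, then Lemma \ref{lem:group} gives $\beta,\gamma\in\Omega$ with $\phi(\beta)\ne\phi(\gamma)$ and
\[
[\Q(\beta,\gamma):\Q]\le4\,[\Q(\phi(\beta),\phi(\gamma)):\Q]\le8n^{3/2}\log_2n.
\]
This contradicts \eqref{eq:pairs} for $n$ large, since $n\nu\ge n^{7/4}$. Thus $\bar G\supset A_m$, which proves \eqref{case1}.

Assume now that we are in case \eqref{case2}. By \eqref{eq:d}, we have $m\ge\nu\ge6$. The kernel $U$ of $G\to\bar G$ is a subgroup of $C_2^m$ that is stable under $A_m$. Suppose that it contains a nonconstant vector. Adding to this vector its image under a suitable $3$-cycle gives a vector of weight $2$, and so $U\supset U_0$. Then $G/U_0$ is a subgroup of $C_2\times S_m$ whose projection contains $A_m$. Its derived subgroup is $\{1\}\times A_m$, and so $G\supset U_0\rtimes A_m$.

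It remains to exclude that $U$ consists of constant vectors. In that case $U$ is central of order at most $2$, and only its identity element fixes a point of $\Omega$. We use Carmichael's presentation of $A_m$ by the generators $t_i=(1\,2\,i)$, $3\le i\le m$, and the relations $t_i^3=(t_it_l)^2=1$ for $i\ne l$ \cite[\S6.3]{CM80}.

Lift each $t_i$ to an element $\tau_i\in G$ of order $3$. Having odd order, $\tau_i$ fixes all the elements of $\Omega$ outside the pairs numbered $1$, $2$ and $i$. Hence $(\tau_i\tau_l)^2\in U$ has a fixed point, and so it is trivial. The $\tau_i$'s therefore generate a subgroup $H\simeq A_m$. It is normal in $G$, because it is the derived subgroup of the preimage $H\times U$ of $A_m$.

The stabilizer in $H$ of a pair is isomorphic to $A_{m-1}$. It has no subgroup of index $2$, and so it fixes both elements of the pair. Thus $H$ has two orbits on $\Omega$, and $G$ permutes them transitively. The stabilizer in $G$ of the orbit containing $\alpha$ corresponds to a quadratic field $K\subset\Q(\alpha)$ with $[\Q(\alpha):K]=m\ge\nu$. This contradicts Proposition \ref{prop:subfield} and completes the proof.
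\end{proof}

\subsection{Polynomials with a fixed number of terms}

The following irreducibility statement is known, and is due to Schinzel. We include a short proof by the method of Ljunggren and Schinzel \cite{Lju60,Sch69}.

\begin{lemma}\label{lem:irreducible}
Let $k\ge2$ and let $f$ be as in \eqref{eq:f}, with nonzero coefficients and $c_0=\pm1$. If $\lambda(\bfa)$ is large in terms of the coefficients, then the non-cyclotomic part of $f$ is irreducible.
\end{lemma}

\begin{proof}
For $w\in\Z[x]$, write $w^*=x^{\deg(w)}w(1/x)$. Set $\Phi(\bfy)=c_0+c_1y_1+\dots+c_ky_k$. Since $k\ge2$, the Laurent polynomials $\Phi(\bfy)$ and $\Phi(\bfy^{-1})$ are coprime. By Theorem \ref{thm:BZ}\eqref{BZ3}, the common roots of $f$ and $f^*$ are roots of unity.

As $\lambda(\bfa)>2$, we have $a_1+a_{k-1}\ne a_k$. Hence $f\ne\pm f^*$, and $f$ is not a product of cyclotomic polynomials. Write $f=gq$ with $g$ irreducible and non-cyclotomic, so that $g\ne\pm g^*$. The polynomial $w=g^*q$ satisfies
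\begin{equation}\label{eq:ljunggren}
w(x)w(1/x)=f(x)f(1/x).
\end{equation}
We claim that $w=\pm f$ or $w=\pm f^*$. The first case is impossible, and the second gives $q=\pm q^*$. The roots of $q$ are then common roots of $f$ and $f^*$, and the lemma follows.

To prove the claim, write $w=\sum_{l=1}^sw_lx^{e_l}$ with $w_l\ne0$ and distinct exponents. The constant terms in \eqref{eq:ljunggren} give $\sum w_l^2=\sum c_i^2$, and so $s$ is bounded. Let $\Gamma\subset\Z^{k+s}$ be the saturation of the subgroup generated by the vectors of norm at most $2$ that are orthogonal to $(a_1,\dots,a_k,e_1,\dots,e_s)$. There are finitely many possibilities for $\Gamma$. Hence $\Gamma\cap(\Z^k\times\{0\})=\{0\}$ when $\lambda(\bfa)$ is large.

The group ring $\mathcal R=\Z[\Z^{k+s}/\Gamma]$ is a ring of Laurent polynomials. Let $y_1,\dots,y_k$, $z_1,\dots,z_s$ be its monomials given by the standard basis, and put $y_0=1$. By the definition of $\Gamma$, two of the monomials $y_i/y_{i'}$ and $z_l/z_{l'}$ are equal if and only if they have the same image under $y_i\mapsto x^{a_i}$, $z_l\mapsto x^{e_l}$. Thus \eqref{eq:ljunggren} lifts to the identity
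\[
\Psi(\bfz)\Psi(\bfz^{-1})=\Phi(\bfy)\Phi(\bfy^{-1})\quad\text{in }\mathcal R,\qquad\text{where }\Psi(\bfz)=\sum_lw_lz_l.
\]
The monomials $y_1,\dots,y_k$ are multiplicatively independent, and $\Phi(y_1^e,\dots,y_k^e)$ is an irreducible polynomial for every $e\ge1$. Hence $\Phi(\bfy)$ is a prime element of $\mathcal R$. It divides $\Psi(\bfz)$ or $\Psi(\bfz^{-1})$, and the identity shows that the quotient is a unit. Specializing and using that $w(0)\ne0$, we obtain the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:few}]
Take $F=c_0y_0+\dots+c_ky_k$, so that $D=c_1a_1y_1+\dots+c_ka_ky_k$. Modulo any prime, the linear form $F$ involves $y_0$, whereas $D$ is nonzero and does not involve $y_0$. Hence every prime is of the first kind, and $\bfa$ is admissible.

By Lemma \ref{lem:irreducible}, the non-cyclotomic part of $f$ is, up to sign, the minimal polynomial of some $\alpha\in Z_\bfa$. Since $a_1+a_{k-1}\ne a_k$, neither $f(1/x)$ nor $f(-1/x)$ is a monomial times $f(x)$. By Lemma \ref{lem:dependent}, any two distinct conjugates of $\alpha$ are multiplicatively independent. In particular we are in case \eqref{case1} of Theorem \ref{thm:main}, and $G\supset A_d$.

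Finally, $\alpha$ is an algebraic integer that is not conjugate to $1/\alpha$, and so $d\h(\alpha)>\log(1.3)$ by Smyth's theorem \cite{Smy71}. Lemma \ref{lem:degrees}\eqref{deg1} then gives $d\ge n\log(1.3)/C_0$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:signs} and \ref{cor:fields}]
The first corollary holds because there are finitely many choices of signs, and the vectors with $\lambda(\bfa)\le B$ lie in finitely many hyperplanes.

For the second one, let $K$ be a number field. The Galois group over $K$ is a subgroup of $G$ of index at most $[K:\Q]$. If it stabilizes a set of $s$ roots with $0<s<d$, then its index is at least $\binom ds\ge d$, because $A_d$ is transitive on such sets. This proves the irreducibility.

The multiplicative relations between the roots span a $G$-stable subspace of $\Q^d$. Since $G$ is doubly transitive, $\Q^d$ is the sum of the line $\Q\cdot(1,\dots,1)$ and of an irreducible hyperplane. The subspace of relations does not contain this hyperplane, as two distinct roots are multiplicatively independent. Hence it is contained in the line, and no nontrivial relation omits a root.
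\end{proof}

\subsection{Polynomials with a large gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Take $k=2$, $\bfa=(1,e)$, and for $F$ the homogenization of $y_2P(y_1)+Q(y_1)$. This form is irreducible over $\Qb$ because $P$ and $Q$ are coprime, and its Newton polytope has dimension $2$. Set $b=\max(\deg(P),\deg(Q))$ and assume that $e>b$. Then $\lambda(\bfa)=e$ and $e\le n\le e+b$. By Theorem \ref{thm:main}, it suffices to show that, for $e$ large, every prime $p$ is of the second kind.

Write $\bar P=EP_1$ and $\bar Q=EQ_1$ with $P_1,Q_1\in\F_p[x]$ coprime. The reduction of $f$ is $Ew$ with $w=x^eP_1+Q_1$, and $w$ has at least $e-b$ nonzero roots, counted with multiplicity. None of them is a root of $Q_1$. Since $x^eP_1/Q_1$ is not a $p$-th power,
\[
\Big(\frac w{Q_1}\Big)'=\Big(\frac{x^eP_1}{Q_1}\Big)'=\frac{x^{e-1}w_1}{Q_1^2}
\]
for a nonzero polynomial $w_1$ of degree at most $2b$. A nonzero root of $w$ of multiplicity $\mu\ge2$ is a root of $w_1$ of multiplicity at least $\mu-1\ge\mu/2$. Hence these multiplicities add up to at most $4b$. Discarding also the roots of $E$, we see that the reduction of $f$ has at least $e-6b\ge n-7b$ simple nonzero roots. This is at least $n-\sqrt n$ as soon as $n\ge49b^2$.
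\end{proof}

\section{Examples}

We give an example for each case of Theorem \ref{thm:main}, and a third one showing that its hypothesis on the primes cannot be dropped.

\begin{example}
Let $B$ be the constant in Theorem \ref{thm:few} for the quadrinomials \eqref{eq:quad}, which we may take to be an integer. Choose coprime integers $u,w>B$, an even integer $m>2B$, and an integer $t$ prime to $m$ with $mu<t<mu+m$. Set
\[
\bfa=(mu,\ t,\ t+mw).
\]
These exponents are coprime. If $\langle\bfb,\bfa\rangle=0$ with $|\bfb|\le B$, then $m$ divides $b_2+b_3$, and so $b_2+b_3=0$ and $b_1u+b_3w=0$. This forces $\bfb=0$. Hence $\lambda(\bfa)>B$, and the non-cyclotomic part of
\[
1+x^{mu}+x^t-x^{t+mw}
\]
has alternating or symmetric Galois group. For $u,w$ fixed and $m\to\infty$, a positive proportion of the roots of this polynomial modulo $2$ are multiple. Thus the prime $2$ is of the first kind but not of the second.
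\end{example}

\begin{example}
For $e\ge8$, the non-cyclotomic part of
\[
x^e(x^3-x-1)+(x^3+x^2-1)
\]
is the minimal polynomial of the Salem number attached to the Coxeter diagram $E_{e+2}$ \cite{GHM09}. For $e=8$, it is Lehmer's polynomial.

Set $P=x^3-x-1$ and $Q=x^3+x^2-1$. Since $Q-P=x(x+1)$ and $P(0)=P(-1)=-1$, the reduction of $P$ modulo any prime $p$ is prime to $x\bar Q$. It is not a $p$-th power, because its derivative $3x^2-1$ is nonzero. Hence Theorem \ref{thm:gap} applies for all large $e$. A Salem number is conjugate to its inverse, and so the Galois group has index at most $4$ in $C_2\wr S_{d/2}$, where $d$ is the degree of this number.
\end{example}

\begin{example}
Let $e>4$ be even and $f=x^e+(x+1)^2$. The hypothesis of Theorem \ref{thm:gap} holds at every odd prime and fails at $2$. The polynomial $f$ is not reciprocal, and so it has a root $\alpha$ that is not a root of unity. The field $\Q(\alpha)$ contains $\alpha^{e/2}/(\alpha+1)$, which is a square root of $-1$. The groups in Theorem \ref{thm:main} contain a transitive perfect subgroup, and so they do not allow a quadratic subfield. Hence the conclusion of that theorem fails for all large even $e$.
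\end{example}

\begin{thebibliography}{BKK23}

\bibitem[AD99]{AD99} F. Amoroso and S. David, \emph{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. Reine Angew. Math. \textbf{513} (1999), 145--179.

\bibitem[AD22]{AD22} F. Amoroso and S. David, \emph{On the Galois group of lacunary polynomials}, Riv. Mat. Univ. Parma \textbf{13} (2022), 19--29.

\bibitem[ALS15]{ALS15} F. Amoroso, L. Leroux and M. Sombra, \emph{Overdetermined systems of sparse polynomial equations}, Found. Comput. Math. \textbf{15} (2015), 53--87.

\bibitem[ASZ17]{ASZ17} F. Amoroso, M. Sombra and U. Zannier, \emph{Unlikely intersections and multiple roots of sparse polynomials}, Math. Z. (2017), arXiv:1412.8059.

\bibitem[AZ00]{AZ00} F. Amoroso and U. Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{29} (2000), 711--727.

\bibitem[BKK23]{BKK23} L. Bary-Soroker, D. Koukoulopoulos and G. Kozma, \emph{Irreducibility of random polynomials: general measures}, Invent. Math. \textbf{233} (2023), 1041--1120.

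\bibitem[BMZ07]{BMZ07} E. Bombieri, D. Masser and U. Zannier, \emph{Anomalous subvarieties---structure theorems and applications}, Int. Math. Res. Not. (2007), Art. ID rnm057.

\bibitem[BV19]{BV19} E. Breuillard and P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. \textbf{223} (2019), 195--249.

\bibitem[BZ95]{BZ95} E. Bombieri and U. Zannier, \emph{Algebraic points on subvarieties of $\Gm^n$}, Int. Math. Res. Not. (1995), 333--347.

\bibitem[CM80]{CM80} H. S. M. Coxeter and W. O. J. Moser, \emph{Generators and relations for discrete groups}, 4th ed., Springer, 1980.

\bibitem[FGS08]{FGS08} M. Filaseta, A. Granville and A. Schinzel, \emph{Irreducibility and greatest common divisor algorithms for sparse polynomials}, Number theory and polynomials, London Math. Soc. Lecture Note Ser., vol. 352, Cambridge Univ. Press, 2008, 155--176.

\bibitem[Gar26]{Gar26} H. Garmi, \emph{Galois groups of trinomials with small coefficients}, arXiv:2610.22764, 2026.

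\bibitem[GHM09]{GHM09} B. Gross, E. Hironaka and C. McMullen, \emph{Cyclotomic factors of Coxeter polynomials}, J. Number Theory \textbf{129} (2009), 1034--1043.

\bibitem[Kir09]{Kir09} J. Kirby, \emph{The theory of the exponential differential equations of semiabelian varieties}, Selecta Math. (N.S.) \textbf{15} (2009), 445--486.

\bibitem[Lju60]{Lju60} W. Ljunggren, \emph{On the irreducibility of certain trinomials and quadrinomials}, Math. Scand. \textbf{8} (1960), 65--70.

\bibitem[LS91]{LS91} M. W. Liebeck and J. Saxl, \emph{Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces}, Proc. London Math. Soc. (3) \textbf{63} (1991), 266--314.

\bibitem[NV79]{NV79} E. Nart and N. Vila, \emph{Equations of the type $X^n+aX+b$ with absolute Galois group $S_n$}, Rev. Univ. Santander \textbf{2} (1979), 821--825.

\bibitem[Osa87]{Osa87} H. Osada, \emph{The Galois groups of the polynomials $X^n+aX^l+b$}, J. Number Theory \textbf{25} (1987), 230--238.

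\bibitem[Sch69]{Sch69} A. Schinzel, \emph{Reducibility of lacunary polynomials I}, Acta Arith. \textbf{16} (1969), 123--160.

\bibitem[Sch00]{Sch00} A. Schinzel, \emph{Polynomials with special regard to reducibility}, with an appendix by U. Zannier, Encyclopedia Math. Appl., vol. 77, Cambridge Univ. Press, 2000.

\bibitem[Sel56]{Sel56} E. S. Selmer, \emph{On the irreducibility of certain trinomials}, Math. Scand. \textbf{4} (1956), 287--302.

\bibitem[Ser79]{Ser79} J.-P. Serre, \emph{Local fields}, Grad. Texts in Math., vol. 67, Springer, 1979.

\bibitem[Smy71]{Smy71} C. J. Smyth, \emph{On the product of the conjugates outside the unit circle of an algebraic integer}, Bull. London Math. Soc. \textbf{3} (1971), 169--175.

\bibitem[Zil02]{Zil02} B. Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. (2) \textbf{65} (2002), 27--44.

\end{thebibliography}

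\end{document}
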